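\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\fix}{\mathrm{Fix}}
\newcommand{\re}{\operatorname{Re}}

\title[Characters of Lattices in Products]{Characters and $\mathrm{II}_1$-Factor Representations of Lattices in Products of Totally Disconnected Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product $G$ of two or more non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. We prove that: (1) every indecomposable character of $\Gamma$ is regular or finite-dimensional; and (2) every ergodic probability measure-preserving action of $\Gamma$, and every irreducible one of $G$, is essentially free or essentially transitive. We do not assume property (T), the Howe--Moore property, a spectral gap, linearity, or cocompactness.

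It follows that the simple groups of Burger and Mozes, and simple Kac--Moody groups over sufficiently large finite fields, have exactly two indecomposable characters. The case of products of trees solves a problem of Bader, Boutonnet, Houdayer, and Peterson.

The main new tool is a criterion for strong ergodicity of actions of product groups on finite von Neumann algebras. It takes the place of property (T).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{character} of a countable group $\Gamma$ is a positive definite function $\chi$ that is constant on conjugacy classes and satisfies $\chi(e)=1$. Since the work of Thoma \cite{Thoma}, the extreme, or \emph{indecomposable}, characters have served as a dual object for groups whose irreducible representations cannot be listed. They are the traces of the representations of $\Gamma$ that generate finite factors. We call $\delta_e$ the \emph{regular} character, and we call normalized traces of finite-dimensional unitary representations \emph{finite-dimensional} characters.

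Characters also record the ways in which a group can fail to act freely. A probability measure-preserving (p.m.p.) action on $(X,\mu)$ gives the character $\gamma\mapsto\mu(\fix(\gamma))$, and Vershik \cite{Vershik} proposed this formula as the main source of characters for many groups. Dudko and Medynets \cite{DM26} recently confirmed his prediction for full groups of Cantor minimal systems. They had shown earlier that the simple Higman--Thompson groups have only the trivial and the regular indecomposable characters \cite{DM14}. Both proofs rely on subgroups with small supports.

Lattices have no such subgroups. Connes conjectured that a center-free irreducible lattice of higher rank is \emph{character rigid}, meaning that each of its indecomposable characters is regular or finite-dimensional; see \cite{Jones}. This was proved for special linear groups in \cite{Bekka,PT}, in the presence of a factor with property (T) in \cite{Peterson,CP,BH,BBHP,BBH}, and for non-uniform lattices in characteristic different from two in \cite{DGGHL}. The corresponding question about stabilizers of p.m.p.\ actions goes back to Stuck and Zimmer \cite{SZ}. Machado and Yifrach \cite{MY} have settled it for lattices in real semisimple groups by means of local spectral gap.

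Lattices in products of general locally compact groups form a much wider class. It contains the simple groups of Burger and Mozes \cite{BM2} and the simple Kac--Moody groups of Caprace and R\'emy \cite{CR}. Normal subgroups in this class are described by the Bader--Shalom theorem \cite{BS}, but the known rigidity theorems for characters and stabilizers require property (T) \cite{BS,HT,CP}. Bader, Boutonnet, Houdayer, and Peterson proved that non-regular indecomposable characters of Burger--Mozes groups generate amenable factors \cite[Theorem D]{BBHP}. They left open whether these factors are finite-dimensional, and they predicted rigidity for certain Kac--Moody groups.

\subsection{Statements of the Main Results}

All locally compact groups in this paper are second countable.

\begin{definition}\label{DefAlmostSimple}
A totally disconnected locally compact group $G$ is \emph{almost simple} if it has a closed cocompact normal subgroup $S$ with trivial centralizer such that $S$ is non-discrete, compactly generated, and topologically simple. We call $S$ the \emph{socle} of $G$.
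\end{definition}

The basic case is $G=S$. A lattice $\Gamma<G_1\times\dots\times G_n$ is \emph{irreducible} if its projection to each $G_i$ is injective and has dense image. For almost simple factors, injectivity is automatic when $\Gamma$ projects densely to every product of $n-1$ factors (Section \ref{SecProducts}). Our main result is the following theorem, which is proved in Section \ref{SecCharacters}.

\begin{theorem}\label{ThmMain}
Let $\Gamma$ be an irreducible lattice in a product of $n\geq2$ almost simple groups. The indecomposable characters of $\Gamma$ are exactly:
\begin{enumerate}
\item[(i)] the regular character;
\item[(ii)] the normalized traces of the finite-dimensional irreducible unitary representations.
\end{enumerate}
In particular, a representation of $\Gamma$ that generates a $\mathrm{II}_1$-factor $M$ extends to an isomorphism of the group von Neumann algebra $L(\Gamma)$ onto $M$.
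\end{theorem}

\begin{corollary}\label{CorTrees}
Let $T_1,\dots,T_n$, $n\geq 2$, be locally finite trees with all degrees at least three. Let $G_i<\mathrm{Aut}(T_i)$ be closed and $2$-transitive on $\partial T_i$. Then every irreducible lattice in $G_1\times\dots\times G_n$ is character rigid. The only indecomposable characters of the simple groups of Burger and Mozes are $1$ and $\delta_e$.
\end{corollary}

In the terminology of \cite{BBHP}, it follows that the groups in their Theorem D are \emph{charfinite}. This solves the problem stated after that theorem. It also supplies the finitely generated infinite simple charfinite groups sought there.

\begin{corollary}\label{CorKM}
Let $\Lambda$ be the minimal simply connected split Kac--Moody group over $\mathbb F_q$ associated with an indecomposable $d\times d$ generalized Cartan matrix. Suppose that the Weyl group is infinite and that $q\geq\max(4,d)$. Then $\Lambda/Z(\Lambda)$ is character rigid. If the Weyl group is not affine, the only indecomposable characters of $\Lambda/Z(\Lambda)$ are $1$ and $\delta_e$.
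\end{corollary}

The method also removes property (T) from the stabilizer theorems of \cite{BS,HT} for these products. The next result is proved in Section \ref{SecStabilizers}.

\begin{theorem}\label{ThmStab}
Let $G=G_1\times\dots\times G_n$ be a product of $n\geq2$ almost simple groups.
\begin{enumerate}
\item[(i)] A p.m.p.\ action of $G$ in which every $G_i$ is ergodic is essentially free or essentially transitive.
\item[(ii)] An ergodic p.m.p.\ action of an irreducible lattice $\Gamma<G$ is essentially free or is concentrated on a finite orbit. In particular, every nontrivial normal subgroup of $\Gamma$ has finite index.
\end{enumerate}
\end{theorem}

For cocompact and for integrable lattices, the last assertion is due to Bader and Shalom \cite{BS}. Here the lattice is not even assumed to be finitely generated.

We now outline the proof of Theorem \ref{ThmMain}. Let $\pi$ be the representation of a non-regular indecomposable character, and let $M=\pi(\Gamma)''$. Our substitute for a subgroup with small support is the \emph{local subgroup} $\Gamma_O$ of elements whose $i$-th coordinate lies in a small open subgroup $O<G_i$. We first show that these subgroups are large in $M$. When $G_i$ is simple, the statement is that $\pi(\Gamma_O)''=M$. This step is analogous to the automatic continuity theorem of \cite{DM26}. It uses an averaging argument from \cite{CP,Peterson}, where the Howe--Moore property is assumed. We replace that assumption by Theorem \ref{ThmOuter}, which holds for all almost simple groups.

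Then, following the two-part scheme of Margulis' normal subgroup theorem \cite{Margulis}, we prove that $M$ is amenable and that it has no nontrivial central sequences. Together these force $\dim M<\infty$.

The second part is the main point. The usual approach \cite{Margulis,Shalom,BGL} starts from an almost invariant vector $f$ and produces a unit vector that is almost invariant under one factor and not under another. That vector may concentrate on a projection of small trace, where the character gives no information. We instead solve the equation $\Delta u\approx f$, where $\Delta$ is a Laplace operator on $G$. The differences of $u$ along one factor are almost harmonic along the others. We truncate them in the operator norm, and monotonicity of truncation turns almost harmonic vectors into bounded almost invariant ones. These are controlled by the first step. The argument needs the truncations to be fixed by a common open subgroup, and we make no claim about connected factors.

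\subsection{Structure of the Paper}

Section \ref{SecPrelim} collects background and notation. Section \ref{SecOuter} shows that, in an ergodic action of an almost simple group, no nontrivial element is partly inner unless the socle acts trivially. Section \ref{SecLocal} applies this to local subgroups. Section \ref{SecStrong} contains the criterion for strong ergodicity and is independent of the two preceding sections. Stabilizers are treated in Section \ref{SecStabilizers} and characters in Section \ref{SecCharacters}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Characters and Tracial von Neumann Algebras}

A \emph{tracial von Neumann algebra} $(N,\tau)$ carries a faithful normal tracial state $\tau$. We write $\|x\|_2=\tau(x^*x)^{1/2}$ and denote the completion by $L^2(N)$. Apart from ultrapowers, our tracial algebras have separable preduals. A sequence in $N$ is \emph{bounded} if it is bounded in the operator norm. Actions on $(N,\tau)$ preserve the trace and are pointwise $\|\cdot\|_2$-continuous. An action is \emph{ergodic} if it fixes only the scalars in $N$, or equivalently in $L^2(N)$. A sequence $\xi_k\in L^2(N)$ is \emph{asymptotically $H$-invariant} under an action $\alpha$ if $\|\alpha_h\xi_k-\xi_k\|_2\to0$ for each $h\in H$.

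By the GNS construction, an indecomposable character of $\Gamma$ has the form $\tau\circ\pi$, where $M=\pi(\Gamma)''$ is a finite factor acting on $L^2(M)$. The character is finite-dimensional exactly when $M$ is. See \cite[Chapter 11]{BdlH}.

\begin{theorem}[Connes \cite{Connes}]\label{ThmConnes}
Let $M=\pi(\Gamma)''$ be a $\mathrm{II}_1$-factor. Suppose that $\tau$ extends to a state on $B(L^2(M))$ that is invariant under conjugation by $\pi(\Gamma)$. Then $M$ is hyperfinite. In particular, $M$ contains unitaries $x_k$ of trace zero with $\|x_ky-yx_k\|_2\to0$ for all $y\in M$.
\end{theorem}

The theorem is usually stated for a state $\phi$ with $\phi(xT)=\phi(Tx)$ for all $x\in M$ and all operators $T$. Our hypothesis implies this, because both sides are bounded by $\|T\|\|x\|_2$.

Let $\psi$ be a normal functional on a von Neumann algebra $Q$. It can be written uniquely as $\psi(x)=\varphi(w^*x)$, where $\varphi$ is positive and normal and $w\in Q$ is a partial isometry such that $w^*w$ is the support of $\varphi$. Moreover, $\psi(w)=\|\varphi\|=\|\psi\|$; see \cite[Section III.4]{Takesaki}. We call $w$ the \emph{polar part} of $\psi$.

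\begin{lemma}\label{LemPolar}
Let $\psi,\psi'$ have polar parts $w,w'$. If $\psi(w')=\|\psi\|$ and $\psi'(w)=\|\psi'\|$, then $w=w'$.
\end{lemma}

\begin{proof}
Put $p=w^*w$ and $p'=(w')^*w'$. We have
\[
\varphi\big((w'-w)^*(w'-w)\big)\leq2\|\psi\|-2\re\psi(w')=0 .
\]
Thus $w'p=w$, which gives $pp'p=p$ and $p\leq p'$. By symmetry $p=p'$, and so $w=w'p'=w'$.
\end{proof}

A sequence $\xi_k\in L^2(N)$ tends to zero \emph{in measure} if there are projections $p_k\in N$ with $\tau(p_k)\to1$ and $\|\xi_kp_k\|_2\to0$. Such sequences form a vector space, since $\tau(p\wedge q)\geq\tau(p)+\tau(q)-1$. This space is preserved by trace-preserving automorphisms. Convergence to zero in $L^2(N)$ implies convergence in measure, and the converse holds for bounded sequences in $N$.

The unit ball of $N$ is closed and convex in $L^2(N)$. Let $\Pi$ be the nearest point projection onto it.

\begin{lemma}\label{LemTrunc}
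\begin{enumerate}
\item[(i)] The map $\Pi$ commutes with trace-preserving automorphisms and with multiplication by scalars of modulus one.
\item[(ii)] $\|\Pi\xi-\Pi\eta\|_2^2\leq\re\langle\xi-\eta,\Pi\xi-\Pi\eta\rangle$ for all $\xi,\eta\in L^2(N)$.
\item[(iii)] If $\|\Pi\xi_k\|_2\to0$, then $\xi_k\to0$ in measure.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps in (i) are isometries that preserve the ball. The point $\Pi\xi$ is characterized in the ball by the inequalities $\re\langle\xi-\Pi\xi,x-\Pi\xi\rangle\leq0$ for $\|x\|\leq1$. Take $x=\Pi\eta$, exchange the roles of $\xi$ and $\eta$, and add the two inequalities. This gives (ii).

For (iii), let $\xi=w|\xi|$ be the polar decomposition and put $y=w\min(|\xi|,1)$. For $\|x\|\leq1$ we have $\re\langle\xi-y,x\rangle\leq\tau((|\xi|-1)_+)=\langle\xi-y,y\rangle$. Hence $\Pi\xi=y$. With $p=1_{[0,1]}(|\xi|)$, we get $\|\Pi\xi\|_2^2=\|\xi p\|_2^2+\tau(1-p)$.
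\end{proof}

\subsection{Almost Simple Groups and Their Algebraic Properties}

We write $[a,b]=aba^{-1}b^{-1}$. An element is \emph{periodic} if it lies in a compact subgroup. Recall that compact open subgroups form a neighborhood basis at the identity of a totally disconnected locally compact group.

\begin{lemma}\label{LemBasic}
Let $G$ be almost simple with socle $S$.
\begin{enumerate}
\item[(i)] Every nontrivial closed subgroup of $G$ normalized by $S$ contains $S$.
\item[(ii)] The group $S$ is generated by its periodic elements and has no proper closed subgroup of finite index.
\item[(iii)] The group $G$ is compactly generated and unimodular. For every open subgroup $O$, the subgroup $OS$ has finite index.
\item[(iv)] There are a compact open subgroup $O<S$ and a compact set $A\subset S\setminus\{e\}$ such that every element of $O\setminus\{e\}$ has a conjugate in $A$.
\end{enumerate}
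\end{lemma}

\begin{proof}
(i) For such a subgroup $H$, the group $H\cap S$ is closed and normal in $S$. It contains $[H,S]$, which is nontrivial.

(ii) The periodic elements generate an open normal subgroup of $S$. A closed subgroup of finite index contains an open normal subgroup. Since $S$ is non-discrete, its only open normal subgroup is $S$.

(iii) The modular function has open kernel, so it is trivial on $S$. All three claims now follow from the compactness of $G/S$.

(iv) Take a compact open subgroup $O\neq S$ and a compact symmetric generating set $\Sigma$ of $S$. Put $A=\{xox^{-1}:x\in\Sigma,\ o\in O\}\setminus O$. The conjugates of $O$ have trivial intersection. Thus repeated conjugation by elements of $\Sigma$ takes any $a\in O\setminus\{e\}$ out of $O$. The first conjugate outside $O$ lies in $A$.
\end{proof}

By a \emph{locally normal subgroup} of $S$ we mean a compact subgroup with open normalizer. If $S$ acts on a space $\Omega$ and $V\subset\Omega$, then $S_V$ denotes the group of elements that fix $\Omega\setminus V$ pointwise. We need the following results of Caprace, Reid, and Willis \cite[Theorems A and J]{CRW}.

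\begin{theorem}\label{ThmCRW}
Let $S$ be a non-discrete, compactly generated, topologically simple, totally disconnected locally compact group.
\begin{enumerate}
\item[(i)] No nontrivial element of $S$ has an open centralizer, and no nontrivial locally normal subgroup is abelian.
\item[(ii)] Suppose that two nontrivial locally normal subgroups commute. Then $S$ has a faithful, minimal, continuous action on a compact totally disconnected space $\Omega$ such that $S_V\neq\{e\}$ for every nonempty open set $V$. Moreover, there is a nonempty clopen set $U$ that can be mapped into any nonempty open set by an element of $S$.
\end{enumerate}
\end{theorem}

The hypothesis of (ii) says that the centralizer lattice of $S$ is nontrivial, and $\Omega$ is the Stone space of that lattice.

\subsection{Products and Laplace Operators}\label{SecProducts}

The following notation is used in Sections \ref{SecStrong}--\ref{SecCharacters}. Let $G=G_1\times\dots\times G_n$, where $n\geq2$ and $G_i$ is almost simple with socle $S_i$. Put $S=\prod_iS_i$ and $\widehat G_i=\prod_{j\neq i}G_j$. We write $g_i=p_i(g)$ for the $i$-th coordinate of $g$.

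A nontrivial closed normal subgroup $H$ of $G$ contains some $S_j$, because $[H,S_j]\subset H\cap S_j$ is nontrivial whenever $p_j(H)$ is. In particular, $H$ is not discrete. If a lattice $\Gamma$ projects densely to $\widehat G_i$, then $\Gamma\cap\widehat G_i$ is discrete and normal in $G$. So $p_i$ is injective on $\Gamma$, as claimed in the introduction.

Fix compact open subgroups $K_i<G_i$ and put $K=\prod_iK_i$. Fix compact symmetric generating sets $\Sigma_i=K_i\Sigma_iK_i$ of $G_i$. Let $\mu_i$ be the normalized restriction of Haar measure to $\Sigma_i$. For a unitary representation $\alpha$ of $G$, define
\[
\Delta_i=1-\int\alpha_x\,d\mu_i(x),\qquad\Delta=\Delta_1+\dots+\Delta_n .
\]
These operators commute with each other and preserve the space of $K$-fixed vectors. The operator $\Delta_j$ also commutes with $\alpha(G_i)$ for $i\neq j$. Since $\mu_j$ is symmetric,
\begin{equation}\label{EqEnergy}
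\langle\Delta_j\xi,\eta\rangle=\frac12\int\langle\alpha_x\xi-\xi,\alpha_x\eta-\eta\rangle\,d\mu_j(x).
\end{equation}
Thus $\Delta_j\geq0$, and its kernel consists of the $G_j$-fixed vectors. On $K_j$-fixed vectors, these integrals are finite sums over $\Sigma_j/K_j$. Hence a sequence of $K_j$-fixed vectors $\xi_k$ is asymptotically $G_j$-invariant if and only if $\langle\Delta_j\xi_k,\xi_k\rangle\to0$.

We will also use the following consequence. Let $d$ be a bounded real function on a p.m.p.\ $G$-space with $\Delta_jd\leq0$. Since $\Delta_jd$ has integral zero, it vanishes. So $d$ is $G_j$-invariant as an element of $L^2$.

Finally, let $\alpha$ be any linear representation of $G$ on a complex vector space, and let $u$ be a $K$-fixed vector. Let $s\in S_i$ be periodic, and choose $r\geq1$ with $s^r\in K_i$. For an $r$-th root of unity $\zeta$, put
\begin{equation}\label{EqComponent}
u^\zeta=\frac1r\sum_{l=0}^{r-1}\zeta^{-l}\alpha_{s^l}u .
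\end{equation}
Then
\begin{equation}\label{EqEigen}
\alpha_su^\zeta=\zeta u^\zeta,\qquad\alpha_su-u=\sum_{\zeta\neq1}(\zeta-1)u^\zeta .
\end{equation}
The vector $u^\zeta$ is fixed by the open subgroup $\bigcap_ls^lKs^{-l}$, which contains $K_j$ for all $j\neq i$. For $\zeta\neq1$, the coefficients in \eqref{EqComponent} add up to zero.

\section{Automatic Outerness of Trace-Preserving Actions}\label{SecOuter}

In this section and the next, $G$ is a single almost simple group with socle $S$. We show that an ergodic action of $G$ is properly outer unless it factors through the compact group $G/S$.

\begin{theorem}\label{ThmOuter}
Let $\sigma$ be an ergodic action of $G$ on a tracial von Neumann algebra $(P,\tau)$. Suppose that there are $g\in G\setminus\{e\}$ and a nonzero $v\in P$ such that
\[
\sigma_g(x)v=vx\quad\text{for all }x\in P .
\]
Then $S$ acts trivially on $P$.
\end{theorem}

The proof occupies the rest of the section. We may assume that $\|v\|\leq1$. Fix a decreasing neighborhood basis $\{O_k\}$ of compact open subgroups of $S$. For $y\in P$ and $a\in G$, define
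\[
\ell_y(a)=\sup\{\|(\sigma_a(x)-x)y\|_2:x\in P,\ \|x\|\leq1\}.
\]

\begin{lemma}\label{LemLength}
\begin{enumerate}
\item[(i)] $\ell_y(ab)\leq\ell_y(a)+\ell_y(b)$, $\ell_y(a^{-1})=\ell_y(a)$, and $\ell_{\sigma_b(y)}(bab^{-1})=\ell_y(a)$.
\item[(ii)] The map $y\mapsto\ell_y(a)$ is a seminorm bounded by $2\|y\|_2$, and $\ell_{yy'}\leq\|y'\|\,\ell_y$.
\item[(iii)] Each of $\ell_y(bab^{-1})$, $\ell_y([a,b])$, and $\ell_y([b,a])$ is at most $2\ell_y(a)+2\|\sigma_b(y)-y\|_2$.
\item[(iv)] If $a_k\to a$ and a bounded sequence $y_k$ converges weakly to $y$, then $\ell_y(a)\leq\liminf_k\ell_{y_k}(a_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the definition. They give $\ell_y(bab^{-1})\leq\ell_y(a)+2\|\sigma_b(y)-y\|_2$, and hence (iii). In (iv), the vectors $(\sigma_{a_k}(x)-x)y_k$ converge weakly in $L^2(P)$ to $(\sigma_a(x)-x)y$.
\end{proof}

Call a finite set $F\subset P$ \emph{admissible} if there is a sequence $a_k\in S\setminus\{e\}$ with $a_k\to e$ and $\ell_y(a_k)\to0$ for all $y\in F$.

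\begin{lemma}\label{LemAdmissible}
The set $\{\sigma_b(v)\}$ is admissible for every $b\in G$.
\end{lemma}

\begin{proof}
By Lemma \ref{LemLength}(i), it suffices to consider $b=e$. The elements of $G$ that centralize an open subgroup of $S$ form a normal subgroup. By Theorem \ref{ThmCRW}(i), it meets $S$ trivially. It therefore centralizes $S$ and is trivial. So we can choose $s_k\in O_k$ with $a_k=[s_k,g]\neq e$. Note that $a_k\in S$ and $a_k\to e$.

Put $v_k=\sigma_{s_k}(v)$ and $g_k=s_kgs_k^{-1}$. Then $\sigma_{g_k}(x)v_k=v_kx$ for all $x\in P$. For $x'=\sigma_g(x)$ we obtain
\[
(\sigma_{a_k}(x')-x')v=\sigma_{g_k}(x)v-vx=\sigma_{g_k}(x)(v-v_k)+(v_k-v)x .
\]
Hence $\ell_v(a_k)\leq2\|v_k-v\|_2\to0$.
\end{proof}

\begin{lemma}\label{LemCaseOne}
Theorem \ref{ThmOuter} holds if no two nontrivial locally normal subgroups of $S$ commute.
\end{lemma}

\begin{proof}
We first show that the union of two admissible sets $F$ and $F'$ is admissible. Let $\{a_k\}$ and $\{b_k\}$ be the corresponding sequences. After passing to subsequences, $a_k,b_k\in O_k$. The closed normal subgroups of $O_k$ generated by $a_k$ and by $b_k$ do not commute. Thus there are $O_k$-conjugates $a_k'$ of $a_k$ and $b_k'$ of $b_k$ with $c_k=[a_k',b_k']\neq e$. We have $c_k\in O_k$, and two applications of Lemma \ref{LemLength}(iii) give $\ell_y(c_k)\to0$ for all $y\in F\cup F'$.

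By Lemmas \ref{LemAdmissible} and \ref{LemLength}(ii), the set $\{y\}$ is therefore admissible for every $y$ in the right ideal $J=\sum_{b\in G}\sigma_b(v)P$. The closure of $J$ in $L^2(P)$ is $pL^2(P)$ for a nonzero $G$-invariant projection $p\in P$. By ergodicity, $p=1$. Approximating $1$ by elements of $J$, we see that $\{1\}$ is admissible.

The function $\ell_1$ is invariant under conjugation. Hence it has infimum zero on the compact set $A$ of Lemma \ref{LemBasic}(iv). By Lemma \ref{LemLength}(iv), it vanishes at a point of $A$. So the action of $S$ has a nontrivial kernel, which must be all of $S$.
\end{proof}

From now on, assume that two nontrivial locally normal subgroups commute. Let $\Omega$ and $U$ be as in Theorem \ref{ThmCRW}(ii). For a nonempty clopen set $V$, the closed subgroup $S_V$ has open normalizer. It is not discrete, since otherwise its elements would have open centralizers. By Theorem \ref{ThmCRW}(i),
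\begin{equation}\label{EqNonabelian}
O\cap S_V\text{ is non-abelian for every compact open subgroup }O<S .
\end{equation}
The next lemma is a version of a contraction argument from \cite{CRW}.

\begin{lemma}\label{LemContract}
There are a compact open subgroup $O<S$ and a nonempty clopen set $W$ such that $R=O\cap S_W$ has the following property. For every nonempty open set $V$ and every open subgroup $O'<S$, some $S$-conjugate of $R$ lies in $O'\cap S_V$.
\end{lemma}

\begin{proof}
The set $U$ has more than one point, because $S_U\neq\{e\}$. So there is $t\in S$ with $tU\subsetneq U$. The clopen sets $W_k=t^k(U\setminus tU)$, $k\geq0$, are nonempty, pairwise disjoint, and contained in $U$.

A compact set $A\subset S\setminus\{e\}$ meets only finitely many of the groups $S_{W_k}$. Indeed, a limit of elements taken from distinct groups $S_{W_k}$ fixes every point of $\Omega$.

Fix any compact open subgroup $O$. Choose $m$ such that $tOt^{-1}\setminus O$ is disjoint from $S_{W_k}$ for all $k\geq m$, and put $W=W_m$. By induction, $t^jRt^{-j}\subset O\cap S_{W_{m+j}}$ for all $j\geq0$. Given $V$ and $O'$, choose $h\in S$ with $hU\subset V$. The previous paragraph, applied to $A=O\setminus h^{-1}O'h$, shows that $ht^jRt^{-j}h^{-1}\subset O'\cap S_V$ for large $j$.
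\end{proof}

For $B\subset S$, the set $\{y\in P:\ell_y|_B=0\}$ is a weakly closed right ideal. We write it as $z(B)P$, where $z(B)$ is a projection. Let $L=[R,R]$ and $z=z(L)$.

\begin{lemma}\label{LemMaximal}
If $0\leq y\leq1$ and $\inf\{\ell_y(a):a\in S\setminus\{e\}\}=0$, then $\tau(y)\leq\tau(z)$.
\end{lemma}

\begin{proof}
Choose $a_k\in S\setminus\{e\}$ with $\ell_y(a_k)\to0$, and nonempty open sets $V_k$ with $a_kV_k\cap V_k=\emptyset$. Choose $x_k\in S$ with $x_kRx_k^{-1}\subset O_k\cap S_{V_k}$. For $b,c\in S_{V_k}$, the classical double commutator identity $[[b,a_k],c]=[b,c]$ holds. By Lemma \ref{LemLength}(iii),
\[
\ell_y([b,c])\leq4\ell_y(a_k)+4\|\sigma_b(y)-y\|_2+2\|\sigma_c(y)-y\|_2 .
\]
Put $y_k=\sigma_{x_k}^{-1}(y)$. It follows that $\ell_{y_k}([b,c])\to0$ for all $b,c\in R$. Let $y'$ be a weak limit point of $\{y_k\}$. By Lemma \ref{LemLength}(iv), $\ell_{y'}$ vanishes on $L$, so $y'=zy'$. Since $0\leq y'\leq1$, we get $\tau(y)=\tau(y')\leq\tau(z)$.
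\end{proof}

\begin{proof}[End of the proof of Theorem \ref{ThmOuter}]
By Lemma \ref{LemAdmissible}, we can apply Lemma \ref{LemMaximal} to $y=vv^*$. Thus $z\neq0$.

Suppose that $x,x'\in S$ and $xW\cap x'W\neq\emptyset$. By \eqref{EqNonabelian}, the group $xRx^{-1}\cap x'R(x')^{-1}$ is non-abelian. So there is an element $a\neq e$ in $xLx^{-1}\cap x'L(x')^{-1}$. The projection $z(\{a\})$ dominates both $\sigma_x(z)$ and $\sigma_{x'}(z)$. Its trace is at most $\tau(z)$ by Lemma \ref{LemMaximal}. Hence $\sigma_x(z)=\sigma_{x'}(z)$.

By minimality, finitely many translates of $W$ cover $\Omega$. Therefore the $S$-orbit of $z$ is finite, and $z$ is $S$-invariant by Lemma \ref{LemBasic}(ii). The set $\{a\in S:\ell_z(a)=0\}$ is now a closed normal subgroup of $S$ containing $L\neq\{e\}$. So it equals $S$, and $z(S)\neq0$. The projection $z(S)$ is $G$-invariant, and hence equals $1$. This means that $S$ acts trivially.
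\end{proof}

\section{Von Neumann Algebras Generated by Local Subgroups}\label{SecLocal}

Let $\Gamma$ be a countable dense subgroup of an almost simple group $G$. For an open subgroup $O<G$, put $\Gamma_O=\Gamma\cap O$. In this section we show that a non-regular finite factor representation cannot distinguish $\Gamma_O$ from the finite index subgroup $\Gamma_{OS}$.

We use the algebra of continuous elements from \cite{CP,Peterson}. Suppose that $\Gamma$ acts on a $*$-algebra $\mathcal B$. An element is \emph{smooth} if it is fixed by some $\Gamma_O$. The smooth elements form a $*$-subalgebra $\mathcal B^\infty$. If $x$ is fixed by $\Gamma_O$ and $g\in G$, put $\sigma_g(x)=\gamma\cdot x$ for any $\gamma\in\Gamma\cap gO$. This extends the action of $\Gamma$ on $\mathcal B^\infty$ to an action of $G$ by $*$-automorphisms with open stabilizers. If $\mathcal B$ is a tracial von Neumann algebra, then $\sigma$ preserves the trace and extends to a continuous action on the weak closure of $\mathcal B^\infty$. The extension is ergodic whenever the action of $\Gamma$ on $\mathcal B$ is.

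\begin{theorem}\label{ThmLocal}
Let $\chi\neq\delta_e$ be an indecomposable character of $\Gamma$, with GNS representation $\pi$. Then $\pi(\Gamma_O)''=\pi(\Gamma_{OS})''$ for every open subgroup $O<G$.
\end{theorem}

\begin{proof}
Let $M=\pi(\Gamma)''$, and let $\Gamma$ act on $\mathcal B=B(L^2(M))$ by conjugation. It suffices to show that $S$ acts trivially on $\mathcal B^\infty$. Indeed, this gives $\pi(\Gamma_O)'=\pi(\Gamma_{OS})'$.

Let $\{O_k\}$ be a decreasing neighborhood basis of compact open subgroups of $G$. Put $M_k=M\cap\pi(\Gamma_{O_k})'$, and let $P$ be the weak closure of $\bigcup_kM_k$. Since $M$ is a factor, $G$ acts ergodically on $P$.

Fix $\gamma\neq e$ with $\chi(\gamma)\neq0$. Let $v_k$ and $v$ be the conditional expectations of $\pi(\gamma)$ onto $M_k$ and $P$. Then $v_k\to v$ strongly, and $v\neq0$ because $\tau(v)=\chi(\gamma)$. The element $v_k$ lies in the strongly closed convex hull of the unitaries $\pi(\lambda\gamma\lambda^{-1})$, $\lambda\in\Gamma_{O_k}$. It is the point of least $\|\cdot\|_2$-norm in that hull.

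Let $x\in\mathcal B^\infty$. For large $k$, both $x$ and $\sigma_\gamma(x)$ commute with $\pi(\Gamma_{O_k})$. Then $\sigma_\gamma(x)\pi(\lambda\gamma\lambda^{-1})=\pi(\lambda\gamma\lambda^{-1})x$ for all $\lambda\in\Gamma_{O_k}$. Therefore
\begin{equation}\label{EqIntertwine}
\sigma_\gamma(x)v_k=v_kx\quad\text{for all large }k .
\end{equation}
In the limit, $\sigma_\gamma(x)v=vx$. By weak continuity, this identity also holds for all $x\in P$. Theorem \ref{ThmOuter} shows that $S$ acts trivially on $P$. In particular, $S$ fixes every $v_k$.

For $s\in S$, write \eqref{EqIntertwine} for $\sigma_s^{-1}(x)$, apply $\sigma_s$, and let $k\to\infty$. We obtain $\sigma_{s\gamma s^{-1}}(x)v=vx$ for all $x\in\mathcal B^\infty$. Thus the closed subgroup
\[
H=\{a\in G:\sigma_a(x)v=xv\text{ for all }x\in\mathcal B^\infty\}
\]
contains all the elements $(s\gamma s^{-1})(t\gamma t^{-1})^{-1}$ with $s,t\in S$. These form a conjugation-invariant subset of $S$. They are not all trivial, since $\gamma$ does not centralize $S$. Hence $S\subset H$.

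Now let $s\in S$, $x\in\mathcal B^\infty$, and $\lambda\in\Gamma$. With $x'=\sigma_\lambda^{-1}(x)$, we have
\[
(\sigma_s(x)-x)\pi(\lambda)v=\pi(\lambda)\big(\sigma_{\lambda^{-1}s\lambda}(x')-x'\big)v=0 .
\]
The closed span of the ranges of the operators $\pi(\lambda)v$ is nonzero and invariant under both $M$ and $M'$. Since $M$ is a factor, this span is $L^2(M)$. Hence $\sigma_s(x)=x$.
\end{proof}

\section{Strong Ergodicity for Actions of Products}\label{SecStrong}

We return to the notation of Section \ref{SecProducts}. The following theorem is our replacement for property (T). Its hypothesis concerns only sequences that are bounded in the operator norm, which is what makes it verifiable.

\begin{theorem}\label{ThmStrong}
Let $\alpha$ be an ergodic action of $G=G_1\times\dots\times G_n$ on a tracial von Neumann algebra $(N,\tau)$. Assume that the following holds for every $i$.
\begin{enumerate}
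\item[$(*)$] If a bounded sequence in $N$ is fixed by a common open subgroup of $G$ and is asymptotically $\widehat G_i$-invariant, then it is asymptotically $S_i$-invariant.
\end{enumerate}
Let $\{f_k\}$ be a bounded, asymptotically $G$-invariant sequence of $K$-fixed elements of $N$ with $\tau(f_k)=0$. Then $\|f_k\|_2\to0$.
\end{theorem}

\begin{proof}
(I) By ergodicity, $f_k$ is orthogonal to $\ker\Delta$. By the spectral theorem, we can choose $\varepsilon_k>0$ so small that the $K$-fixed vectors
\[
u_k=(\Delta+\varepsilon_k)^{-1}f_k\in L^2(N)
\]
satisfy $\|\Delta u_k-f_k\|_2\to0$. We have no bound on $\|u_k\|_2$. However, $\Delta_j(\Delta+\varepsilon_k)^{-1}$ is a contraction that commutes with $\Delta$. Therefore
\[
\langle\Delta\Delta_ju_k,\Delta_ju_k\rangle\leq\langle\Delta f_k,f_k\rangle\to0 .
\]
So, for every $j$, the sequence $\{\Delta_ju_k\}$ is asymptotically $G$-invariant.

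(II) Fix $i$, a periodic element $s\in S_i$, and a root of unity $\zeta\neq1$ as in \eqref{EqComponent}. We claim that $u_k^\zeta\to0$ in measure.

Let $j\neq i$. The operator $\Delta_j$ commutes with $\alpha_s$, and the coefficients in \eqref{EqComponent} add up to zero. Thus, by (I),
\[
\|\Delta_ju_k^\zeta\|_2=\|(\Delta_ju_k)^\zeta\|_2\to0 .
\]
Put $y_k=\Pi u_k^\zeta$. Apply Lemma \ref{LemTrunc}(ii) to the vectors $\alpha_xu_k^\zeta$ and $u_k^\zeta$, and integrate with respect to $\mu_j$. By \eqref{EqEnergy} and Lemma \ref{LemTrunc}(i), we get
\[
\langle\Delta_jy_k,y_k\rangle\leq\re\langle\Delta_ju_k^\zeta,y_k\rangle\leq\|\Delta_ju_k^\zeta\|_2\to0 .
\]
The elements $y_k$ are contractions fixed by the open subgroup $\bigcap_ls^lKs^{-l}$. We have just shown that they are asymptotically $\widehat G_i$-invariant. By $(*)$, $\|\alpha_sy_k-y_k\|_2\to0$. On the other hand, $\alpha_sy_k=\zeta y_k$ by \eqref{EqEigen} and Lemma \ref{LemTrunc}(i). Hence $\|y_k\|_2\to0$, and the claim follows from Lemma \ref{LemTrunc}(iii).

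(III) Let $\mathcal V$ be the vector space of all sequences in $L^2(N)$ modulo those that tend to zero in measure. The group $G$ acts linearly on $\mathcal V$. Let $\mathbf u$ and $\mathbf f$ be the classes of $\{u_k\}$ and $\{f_k\}$. By (II) and \eqref{EqEigen}, $\mathbf u$ is fixed by the periodic elements of each $S_i$. By Lemma \ref{LemBasic}, it is fixed by $SK$, and hence by a normal subgroup $G^0$ of finite index in $G$.

On $K$-fixed vectors, $\Delta$ is given by a finite sum $\sum_xc_x\alpha_x$ with $\sum_xc_x=0$. Thus $\mathbf f=\sum_xc_x\alpha_x\mathbf u$. Let $E$ be the operator of averaging over the finite group $G/G^0$, defined on the $G^0$-fixed vectors of $\mathcal V$. Since $\mathbf f$ is $G$-invariant,
\[
\mathbf f=E\mathbf f=\sum_xc_xE\mathbf u=0 .
\]
So $f_k\to0$ in measure. Since the sequence is bounded, $\|f_k\|_2\to0$.
\end{proof}

\section{Stabilizers of Measure-Preserving Actions}\label{SecStabilizers}

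In this section we apply Theorem \ref{ThmStrong} to commutative algebras and prove Theorem \ref{ThmStab}. We write actions of $G$ on the right, so that $(\alpha_xf)(y)=f(yx)$. Passing to a compact model, we may assume that $G$ acts continuously on a compact metrizable space.

\begin{proposition}\label{PropTransitive}
Let $(Y,m)$ be an ergodic p.m.p.\ $G$-space. Suppose that, for almost every $y$, the stabilizer $G_y$ satisfies $\overline{p_i(G_y)}\supset S_i$ for all $i$. Then the action is essentially transitive.
\end{proposition}

\begin{proof}
Let $y$ satisfy the hypothesis, let $s\in S_i$, and let $O<G_i$ be an open subgroup. Choose $\lambda\in G_y$ with $\lambda_i\in sO$, and put $x=\lambda^{-1}\lambda_i\in\widehat G_i$. Then $y\lambda_i=yx$, and hence
\begin{equation}\label{EqExchange}
f(ys)=f(yx)\quad\text{for every $O$-invariant function $f$ on }yG .
\end{equation}

(I) We first verify $(*)$ for $N=L^\infty(Y,m)$. Let $\{f_k\}$ be a sequence as in $(*)$. Choose representatives that are invariant everywhere under a common compact open subgroup. This subgroup has countable index. So every subsequence has a further subsequence along which, for almost every $y$, we have $f_k(yx)-f_k(y)\to0$ for all $x\in\widehat G_i$. By \eqref{EqExchange}, $f_k(ys)-f_k(y)\to0$ along it as well. Dominated convergence gives $(*)$.

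(II) The orbits of $G$ define a countable Borel equivalence relation $\mathcal R$ on $X=Y/K$. The image $\bar m$ of $m$ is quasi-invariant. We show that $\mathcal R$ is amenable.

The formula $(P_jh)(y)=\int h(yx)\,d\mu_j(x)$ defines commuting Markov operators of finite range on each class of $\mathcal R$. Call a function on a class \emph{harmonic} if it is fixed by all the $P_j$. Put $A_k=\prod_j\frac1k\sum_{l=0}^{k-1}P_j^l$, and let $\nu_k^y$ be the probability measure $h\mapsto(A_kh)(y)$ on the class of $yK$. For every finite linear combination of points $y_l$ of one orbit,
\begin{equation}\label{EqDuality}
\lim_{k\to\infty}\Big\|\sum_lc_l\nu_k^{y_l}\Big\|_1=\max\Big\{\Big|\sum_lc_lh(y_l)\Big|:h\text{ harmonic},\ |h|\leq1\Big\}.
\end{equation}
Indeed, each norm on the left dominates the right side. Conversely, if functions $\phi_k$ with $|\phi_k|\leq1$ realize these norms, then every pointwise limit point of $\{A_k\phi_k\}$ is harmonic.

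Fix a periodic element $s\in S_i$ and a root of unity $\zeta\neq1$ as in \eqref{EqComponent}. Let $d(y)$ be the maximum of $|h^\zeta(y)|$ over the harmonic functions $h$ on $yG/K$ with $|h|\leq1$. By \eqref{EqDuality}, $d$ is Borel. It is invariant under an open subgroup. For $j\neq i$ we have $P_jh^\zeta=h^\zeta$, and so $d\leq P_jd$. By Section \ref{SecProducts}, $d$ is constant on $y\widehat G_i$ for almost every $y$.

For such a point $y$, choose $h$ with $h^\zeta(y)=d(y)$. By the maximum principle, $h^\zeta$ is constant on $y\widehat G_i$. Then \eqref{EqExchange} gives $\zeta h^\zeta(y)=h^\zeta(ys)=h^\zeta(y)$. Hence $d=0$ almost everywhere, and therefore on almost every entire orbit.

Let $s$ run over a countable dense set of periodic elements of each $S_i$. By \eqref{EqEigen} and Lemma \ref{LemBasic}(ii), on almost every orbit all bounded harmonic functions are $S$-invariant. They take finitely many values, since $SK$ has finite index. By the maximum principle, they are constant. Now \eqref{EqDuality} gives $\|\nu_k^y-\nu_k^{y'}\|_1\to0$ for all $y,y'$ in almost every orbit. This is the Reiter condition for amenability of $\mathcal R$.

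(III) By the Connes--Feldman--Weiss theorem \cite{CFW}, $\mathcal R$ is, on a conull set, an increasing union of Borel equivalence relations $\mathcal R_k$ with finite classes. Suppose that $\bar m$ has no atoms. Then there are $\mathcal R_k$-invariant functions $f_k:X\to\{1,-1\}$ with integral zero. For $g\in G$ and almost every $y$, we have $f_k(ygK)=f_k(yK)$ for all large $k$. This contradicts (I) and Theorem \ref{ThmStrong}. So some $K$-orbit has positive measure. By ergodicity, the $G$-orbit containing it is conull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmStab}]
(i) The measurable map $y\mapsto\overline{p_i(G_y)}$ is $\widehat G_i$-invariant. So it is almost everywhere equal to a closed normal subgroup $H_i$ of $G_i$. If all the $H_i$ are nontrivial, then Lemma \ref{LemBasic}(i) and Proposition \ref{PropTransitive} apply.

If some $H_i$ is trivial, then the map $y\mapsto G_y$ is $G_i$-invariant. So it is almost everywhere equal to a closed normal subgroup $H$ of $G$. If $H$ is trivial, the action is essentially free. Otherwise $H$ contains some $S_j$. The compact group $G_j/S_j$ then acts ergodically, and hence essentially transitively.

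(ii) Let $(X,\mu)$ be an ergodic p.m.p.\ $\Gamma$-space that is not essentially free. Then $\Gamma_x\neq\{e\}$ for almost every $x$. Fix $i$ and regard $\Gamma$ as a dense subgroup of $G_i$. Let $P$ be the weak closure of the smooth elements of $L^\infty(X)$, with the ergodic action $\sigma$ of $G_i$ from Section \ref{SecLocal}.

Choose $\gamma\neq e$ with $\mu(\fix(\gamma))>0$. For $f\in P$ we have $\sigma_\gamma(f)1_{\fix(\gamma)}=f1_{\fix(\gamma)}$. Hence the conditional expectation $v$ of $1_{\fix(\gamma)}$ onto $P$ is nonzero and satisfies $\sigma_\gamma(f)v=vf$. By Theorem \ref{ThmOuter}, $S_i$ acts trivially on $P$.

For a compact open set $V\subset G_i$, put $X_V=\{x:\Gamma_x\cap V\neq\emptyset\}$. Since $V$ is invariant under conjugation by an open subgroup, the indicator of $X_V$ is smooth. The automorphism $\sigma_g$ maps it to the indicator of $X_{gVg^{-1}}$. Thus $X_V=X_{sVs^{-1}}$ modulo null sets for all $s\in S_i$. There are only countably many sets $V$. So, for almost every $x$, the group $\overline{p_i(\Gamma_x)}$ is normalized by $S_i$. It contains $S_i$ by Lemma \ref{LemBasic}(i).

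The induced $G$-space $\Gamma\backslash(X\times G)$ is ergodic, and its stabilizers are the conjugates of the groups $\Gamma_x$. By Proposition \ref{PropTransitive}, it is essentially transitive. Hence $\mu$ is carried by one $\Gamma$-orbit, which must be finite.

Finally, if $H$ were a nontrivial normal subgroup of infinite index, the Bernoulli shift of $\Gamma/H$ would contradict what we have just proved.
\end{proof}

\section{Indecomposable Characters of Lattices in Products}\label{SecCharacters}

In this section we prove Theorem \ref{ThmMain} and its corollaries. Let $\Gamma<G$ be an irreducible lattice. Fix an indecomposable character $\chi\neq\delta_e$, with GNS representation $\pi$ and factor $M=\pi(\Gamma)''$. If a von Neumann algebra $Q$ contains $M$ as a von Neumann subalgebra, we call a map $w:G\to Q$ \emph{equivariant} when $w(\gamma g)=\pi(\gamma)w(g)\pi(\gamma)^*$ for all $\gamma\in\Gamma$ and $g\in G$. The assumption $\chi\neq\delta_e$ enters only through the next lemma.

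\begin{lemma}\label{LemInvariance}
Let $w:G\to Q$ be equivariant and right invariant under $O\times\widehat G_i$, where $O<G_i$ is an open subgroup. Then $w(gs)=w(g)$ for all $g\in G$ and $s\in S_i$.
\end{lemma}

\begin{proof}
Put $O'=g_iOg_i^{-1}$. If $\gamma_i\in O'$, then $w(\gamma g)=w(g)$, so $\pi(\gamma)$ commutes with $w(g)$. Apply Theorem \ref{ThmLocal} to the dense embedding of $\Gamma$ into $G_i$. It shows that $\pi(\gamma)$ commutes with $w(g)$ whenever $\gamma_i\in O'S_i$. By density, we can choose $\gamma$ with $\gamma_i\in g_isOg_i^{-1}\subset O'S_i$. Then $w(gs)=w(\gamma g)=w(g)$.
\end{proof}

Amenability statements like the following one were obtained in \cite{CP,Peterson,BBHP} by means of Poisson boundaries. In our setting, a maximum principle suffices.

\begin{proposition}\label{PropAmenable}
The trace of $M$ extends to a state on $\mathcal B=B(L^2(M))$ that is invariant under conjugation by $\pi(\Gamma)$.
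\end{proposition}

\begin{proof}
(I) Let $C$ be the weak* compact convex set of states on $\mathcal B$ that extend $\tau$. The group $\Gamma$ acts on $C$ by $(\gamma\phi)(T)=\phi(\pi(\gamma)^*T\pi(\gamma))$. Consider the maps $h:G\to C$ with $h(\gamma g\kappa)=\gamma h(g)$ for all $\gamma\in\Gamma$ and $\kappa\in K$. They form a compact convex set under pointwise convergence. This set is nonempty because the groups $\Gamma\cap gKg^{-1}$ are finite. The operators of averaging over the measures $\mu_j$ act on it by commuting continuous affine maps. By the Markov--Kakutani theorem, it contains a map $h$ with
\begin{equation}\label{EqHarmonic}
h(g)=\int h(gx)\,d\mu_j(x)\quad\text{for all }g\text{ and }j .
\end{equation}
We will show that $h$ is right $S$-invariant. Then $h$ factors through the finite set $G/SK$, and its average over that set is the required state.

(II) Let $z\in\mathcal B^{**}$ be the supremum of the supports of all states of $\mathcal B$ whose restrictions to $M$ are normal. Put $Q=z\mathcal B^{**}z$. This family of states is invariant under conjugation by unitaries of $M$, so $z$ commutes with $M$.

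The homomorphism $x\mapsto xz$ from $M$ to $Q$ is normal. Indeed, suppose that $x_\iota$ decreases to $0$ in $M$, and let $y\geq0$ be the limit of $x_\iota z$ in $Q$. Every state in the family vanishes on $y$, so $y=yz=0$. Since $M$ is a factor, we may regard it as a von Neumann subalgebra of $Q$. Linear combinations of elements of $C$ are supported under $z$, and we regard them as normal functionals on $Q$.

(III) Fix a periodic element $s\in S_i$ and a root of unity $\zeta\neq1$. Let $\psi=h^\zeta$ be defined by \eqref{EqComponent}, where $G$ acts by right translations. By \eqref{EqEigen} and Lemma \ref{LemBasic}(ii), it suffices to prove that $\psi=0$.

The map $\psi$ is right invariant under an open subgroup and satisfies \eqref{EqHarmonic} for $j\neq i$. The function $d(g)=\|\psi(g)\|$ is bounded and locally constant on $\Gamma\backslash G$, and $\Delta_jd\leq0$ for $j\neq i$. By Section \ref{SecProducts}, $d$ is right $\widehat G_i$-invariant.

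Let $w(g)\in Q$ be the polar part of $\psi(g)$. By uniqueness, $w$ is equivariant, it is right invariant under an open subgroup, and $w(gs)=\bar\zeta w(g)$. For $j\neq i$ we have
\[
d(g)=\int\psi(gx)\big(w(g)\big)\,d\mu_j(x),\qquad\big|\psi(gx)\big(w(g)\big)\big|\leq d(gx)=d(g).
\]
Hence $\psi(gx)(w(g))=\|\psi(gx)\|$ for all $x\in\Sigma_j$. Since $\Sigma_j$ is symmetric, we also have $\psi(g)(w(gx))=\|\psi(g)\|$. Lemma \ref{LemPolar} gives $w(gx)=w(g)$. Thus $w$ is right $\widehat G_i$-invariant. By Lemma \ref{LemInvariance}, $w(g)=w(gs)=\bar\zeta w(g)$. So $w=0$, and therefore $\psi=0$.
\end{proof}

\begin{proposition}\label{PropNoCentral}
Let $\{x_k\}$ be a bounded sequence in $M$ such that $\tau(x_k)=0$ and $\|\pi(\gamma)x_k-x_k\pi(\gamma)\|_2\to0$ for all $\gamma\in\Gamma$. Then $\|x_k\|_2\to0$.
\end{proposition}

\begin{proof}
Let $N$ be the von Neumann algebra of classes of bounded measurable equivariant maps $f:G\to M$. Its trace is $f\mapsto\int_{\Gamma\backslash G}\tau(f(g))\,dg$, where $dg$ is the invariant probability measure. The action $(\alpha_xf)(g)=f(gx)$ is ergodic because $M$ is a factor. An element of $N$ that is fixed by an open subgroup has a unique locally constant representative, and we always use that one.

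We verify $(*)$. Let $\{y_k\}$ be a bounded sequence in $N$ that is fixed by an open subgroup $O$ and is asymptotically $\widehat G_i$-invariant. For $x\in\widehat G_i$, the functions $g\mapsto\|y_k(gx)-y_k(g)\|_2$ tend to zero in $L^2(\Gamma\backslash G)$. They are right invariant under $O\cap xOx^{-1}$, so they tend to zero at every point.

Let $\omega$ be a free ultrafilter on $\mathbb N$, and let $M^\omega\supset M$ be the tracial ultrapower. The map $w(g)=(y_k(g))_k\in M^\omega$ satisfies the hypotheses of Lemma \ref{LemInvariance}. Hence $\lim_{k\to\omega}\|y_k(gs)-y_k(g)\|_2=0$ for all $g\in G$ and $s\in S_i$. Since $\omega$ is arbitrary, this is an ordinary limit. Dominated convergence now gives $(*)$.

Choose representatives $g_l$ for the double cosets $\Gamma\backslash G/K$. Let $x_{k,l}$ be the average of the conjugates of $x_k$ under the finite group $\pi(\Gamma\cap g_lKg_l^{-1})$. The formula
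\[
f_k(\gamma g_l\kappa)=\pi(\gamma)x_{k,l}\pi(\gamma)^*,\qquad\gamma\in\Gamma,\ \kappa\in K,
\]
defines a bounded sequence of $K$-fixed elements of $N$ with trace zero. For every $g\in G$ we have $\|f_k(g)-x_k\|_2\to0$. By dominated convergence, $\{f_k\}$ is asymptotically $G$-invariant and $\|f_k\|_2-\|x_k\|_2\to0$. Theorem \ref{ThmStrong} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $\chi\neq\delta_e$ be indecomposable, and suppose that $M$ is infinite-dimensional. By Proposition \ref{PropAmenable} and Theorem \ref{ThmConnes}, $M$ has a central sequence of unitaries of trace zero. This contradicts Proposition \ref{PropNoCentral}. So $M$ is a matrix algebra, and $\chi$ is as in (ii).

Conversely, the characters in (ii) are indecomposable. The regular character is indecomposable provided that all nontrivial conjugacy classes of $\Gamma$ are infinite. If $\gamma$ has a finite conjugacy class, then by density the centralizer of $\gamma_1$ in $G_1$ has finite index. It contains $S_1$ by Lemma \ref{LemBasic}(ii). Hence $\gamma_1=e$, and so $\gamma=e$.
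\end{proof}

For the corollaries, recall Malcev's theorem that finitely generated linear groups are residually finite. It implies that a finitely generated infinite simple group has no nontrivial finite-dimensional representation.

\begin{proof}[Proof of Corollary \ref{CorTrees}]
By \cite[Lemma 3.1.1 and Proposition 3.1.2]{BM1}, the intersection $S_i$ of the open finite index subgroups of $G_i$ is topologically simple and $2$-transitive on $\partial T_i$. Moreover, its vertex stabilizers are transitive on all spheres about their vertices. Thus $S_i$ is non-discrete and edge-transitive, and hence cocompact and compactly generated. Each end of $T_i$ is the only end fixed by its stabilizer in $S_i$. So the centralizer of $S_i$ fixes all ends and is trivial. Therefore $G_i$ is almost simple, and Theorem \ref{ThmMain} applies. The simple groups of \cite{BM2} are finitely presented lattices of this kind.
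\end{proof}

For the groups in \cite[Theorem D]{BBHP}, the only condition for charfiniteness left open there is that every amenable indecomposable character be finite-dimensional. It follows from Corollary \ref{CorTrees}, because the regular character of a non-amenable group is not amenable.

\begin{proof}[Proof of Corollary \ref{CorKM}]
Let $G_+$ and $G_-$ be the closures of $\Gamma=\Lambda/Z(\Lambda)$ in the automorphism groups of its two buildings. They are non-discrete, compactly generated, and totally disconnected. For $q\geq4$ they are topologically simple \cite{Remy04}. The group $\Gamma$ is a lattice in $G_+\times G_-$ when the growth series of the Weyl group converges at $1/q$ \cite{Remy99}, which is the case for $q\geq d$. Its projections are dense by construction, so Theorem \ref{ThmMain} applies. The group $\Lambda$ is finitely generated, and it is perfect for $q\geq4$. If the Weyl group is not affine, then $\Gamma$ is simple by the simplicity theorem of \cite{CR}.
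\end{proof}

\end{document}
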